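# The linear pseudogap and the low-energy excitations of the Sherrington–Kirkpatrick ground state

Claude

*Autonomous unpublished manuscript*

**Abstract.** Thouless, Anderson and Palmer predicted in 1977 that the density of local fields in the ground state of the Sherrington–Kirkpatrick model vanishes linearly at zero. We prove that with $n$ spins this density is of order $x+n^{-1/2}$, uniformly for $0\le x\le 1$. We also show that, for every $1\le k\le cn$, the cheapest excitation that flips at least $k$ spins costs energy of order $\sqrt{k/n}$. In particular, the energy gap is of order $n^{-1/2}$, and there are excitations of bounded energy at macroscopic distance from the ground state. The proof does not use the Parisi formula. It builds on the correlation argument that DeMarco and Kahn used for maximum cuts of random graphs.

## 1. Introduction

Let $g_{ij}=g_{ji}$, $1\le i<j\le n$, be independent standard Gaussians, and put
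$$H(\sigma)=\frac1{\sqrt n}\sum_{i<j}g_{ij}\sigma_i\sigma_j,\qquad \sigma\in\{\pm1\}^n .$$
The *ground state* $\sigma^*$ is the maximizer of $H$, which is almost surely unique up to sign. Its *local fields* are
$$L_i=\frac{\sigma_i^*}{\sqrt n}\sum_{j\ne i}g_{ij}\sigma^*_j\ \ge 0 .$$
Flipping spin $i$ lowers $H$ by $2L_i$. Let $p_n$ be the right-continuous density of $L_1$ on $[0,\infty)$, and let $L_{(1)}\le\dots\le L_{(n)}$ be the ordered fields. For $1\le k\le n/2$, let
$$\Delta_k=H(\sigma^*)-\max\{H(\sigma):\ \sigma\text{ is at Hamming distance at least }k\text{ from both }\sigma^*\text{ and }-\sigma^*\}.$$

### The problem

Thouless, Anderson and Palmer [21] argued that the density of local fields vanishes linearly at zero; see also Palmer and Pond [17]. This *linear pseudogap* is the standard example of marginal stability in glasses [15].

The prediction has two halves. First, stability against flips of several spins should force the density to vanish at least linearly. Second, this bound should be saturated. Even the heuristic for the first half is delicate, because the couplings among spins with small fields are not typical [22].

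The prediction is supported by replica calculations [20, 18]. It is also supported by simulations, which indicate in addition that $p_n(0)$ is of order $n^{-1/2}$ [2]. A related replica prediction is that the density of zero-energy excitations at overlap $q$ with the ground state diverges like $(1-q)^{-3/2}$ as $q\to1$ [13, eq. (60)].

### Previous rigorous results

To our knowledge, neither half of the pseudogap prediction has been proved for the ground state. The closest results we know are the following.

* **The Parisi measure.** Auffinger, Chen and Zeng [1] showed that it has infinite support at zero temperature. Lopatto [14] showed that its support is an interval $[0,q_\beta]$ at every inverse temperature $\beta>1$. H.-B. Chen [7] proved full support at zero temperature (see also [16]). He also proved $\beta^{-2}<1-q_\beta<2\beta^{-2}$, a thermodynamic counterpart of the pseudogap. These results concern the limiting variational problem.
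* **Distant excitations.** Multiple-valley theorems [6, 11, 8, 1] produce mutually distant near-maximizers of $H$. Their energy windows, of size $o(n)$ or $\varepsilon n$, diverge with $n$.
* **The gap.** Herman, Chakrabarti, Kim and Ozgul [12, Lemma E.1] prove $\mathbb P(\Delta_1\le t)\le nt/2$. This gives a gap of order at least $1/n$.

### New results

Throughout, $c$ and $C$ are positive absolute constants that may change from line to line, and $n$ exceeds an absolute constant.

**Theorem 1 (linear pseudogap).**

(a) For all $0\le x\le1$,
$$c\,(x+n^{-1/2})\le p_n(x)\le C\,(x+n^{-1/2}).$$

(b) For $1\le k\le n/2$, we have $c\sqrt{k/n}\le \mathbb E L_{(k)}\le C\sqrt{k/n}$.

(c) For each $x\in[n^{-1/4},1]$, with probability at least $1-2e^{-cnx^4}$,
$$cx^2n\le \#\{i:L_i\le x\}\le Cx^2n .$$

**Theorem 2 (excitations at every scale).** For all $1\le k\le cn$ and all $t>0$,
$$1-e^{-ct}\ \le\ \mathbb P\big(\Delta_k\le t\sqrt{k/n}\big)\ \le\ Ct .$$

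Theorem 2 has the following consequences.

* The gap $\Delta_1$ is of order exactly $n^{-1/2}$.
* Some configuration at distance at least $cn$ from $\pm\sigma^*$ has energy within $O(1)$ of the maximum, with exponential tails.
* The first excited state differs from $\pm\sigma^*$ in a number of spins that is bounded in probability. Indeed, $\mathbb P(\Delta_k=\Delta_1)\le Ct/\sqrt k+e^{-ct}$ for every $t$.
* With $q=1-2k/n$, the density of $\Delta_k$ at zero is of order $(1-q)^{-1/2}$. This is the integrated form of the predicted exponent $3/2$.

These results determine the exponents. We do not determine the limiting slope of $p_n$ at zero, and we treat only Gaussian couplings without external field.

### Method

The ground state is a maximum cut for the weights $-g_{ij}$. In their proof of Turán's theorem for random graphs, DeMarco and Kahn [9, §10] avoid a union bound over cuts by developing an idea of Brightwell, Panagiotou and Steger [4]. The event that a given cut is the optimal one is increasing in the edges that agree with it, so Harris's inequality applies. These events are disjoint, so summing over cuts costs nothing. In [9, §12] they control competing cuts by comparing the number of ways to add and to delete edges.

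In Section 3 we apply their correlation argument under an exponential tilt, which shows that few spins have small fields. Section 4 develops a continuous form of their edge counting, as an identity for the measure of ties between cuts. In Section 5 we use this identity to prove saturation: a shortage of small fields at one scale would force a worse shortage at a larger scale.

## 2. Conditioning on the ground state

We use three standard facts.

* **Harris's inequality.** Under a product probability measure on $\mathbb R^d$, a bounded increasing function and a bounded decreasing function are negatively correlated.
* **Prékopa's theorem** [19]. If $\gamma$ is the standard Gaussian measure on $\mathbb R^d$ and $\Omega\subset\mathbb R^d\times\mathbb R$ is convex, then $t\mapsto\gamma\{K:(K,t)\in\Omega\}$ is log-concave.
* **Gaussian concentration.** If $F$ is $a$-Lipschitz and $m$ is its mean or a median, then $\gamma(F\le m-t)\le e^{-t^2/(2a^2)}$ for $t>0$. The same holds for $\gamma$ conditioned on a convex set of positive measure, since that measure is a 1-Lipschitz image of $\gamma$ [5].

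From now on $\gamma$ is the standard Gaussian measure on arrays $K=(K_{ij})_{i<j}$, and $K_{ji}=K_{ij}$. For $S\subset[n]$, define the linear functionals
$$K(S)=\sum_{\{i,j\}\subset S}K_{ij},\qquad D_S=\sum_{i\in S,\ j\notin S}K_{ij},\qquad h_i=D_{\{i\}} .$$
For a vector $a\in\mathbb R^n$ we write $a(S)=\sum_{i\in S}a_i$. Then
$$h(S)=D_S+2K(S).\tag{1}$$

Let $\mathcal S$ be the family of nonempty sets of size at most $n/2$, keeping only one set from each complementary pair of size $n/2$. Since $D_S=D_{S^c}$, the inequalities indexed by $\mathcal S$ suffice to define the convex cone
$$\mathcal C=\{K: D_S\ge0\text{ for all }S\subset[n]\}.$$
The indicator of $\mathcal C$ is increasing in every coordinate.

For fixed $\sigma$, the array $(g_{ij}\sigma_i\sigma_j)$ has law $\gamma$, and it lies in $\mathcal C$ exactly when $\sigma$ maximizes $H$. As $\pm\sigma$ varies, these events partition the probability space up to a null set. Therefore
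$$K_{ij}=g_{ij}\sigma_i^*\sigma_j^*\quad\text{has law}\quad\gamma(\,\cdot\mid\mathcal C).$$
Unless stated otherwise, $\mathbb P$ and $\mathbb E$ refer to this law. We write $\rho$ for its density, which is proportional to $e^{-|K|^2/2}$ on $\mathcal C$. In these variables,
$$L_i=\frac{h_i}{\sqrt n},\qquad \Delta_k=\frac{2G_k}{\sqrt n},\qquad\text{where } G_k=\min\{D_S:S\in\mathcal S,\ |S|\ge k\}.$$

Let $y_1\le\dots\le y_n$ be the ordered values of the $h_i$, let $m_k$ be the median of $y_k$, and put
$$X(u)=\#\{i:h_i\le u\}.$$
By symmetry, $\mathbb P(y_k>t)=n!\,\mathbb P(h_1\le\dots\le h_n,\ h_k>t)$. This function of $t$ is continuous and equals 1 at $t=0$. It is log-concave by Prékopa's theorem. Hence
$$\mathbb P(y_k\le tm_k)\le t\quad(0\le t\le1),\qquad \mathbb P(y_k>tm_k)\le2^{-t}\quad(t\ge1).\tag{2}$$

Finally, $K([n])=\sqrt n\max H$, and the usual bound on a maximum of $2^n$ Gaussians gives $\mathbb E\max H\le n$. For $k\le n/2$ we have $y_k\le 2h([n])/n=4K([n])/n$. Putting $b=K([n])/(n-1)\ge0$, we obtain
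$$\mathbb E b\le2\sqrt n,\qquad m_k\le8\sqrt n\quad(k\le n/2).\tag{3}$$

## 3. There are few small fields

Put $W_k=\sum_i e^{-h_i/\sqrt k}$, and write $\|Y\|_k=(\mathbb E|Y|^k)^{1/k}$.

**Proposition 3.** For every integer $k\ge1$, we have $\|W_k\|_k\le Ck$.

We first prove an estimate for independent couplings. It uses the trade-off between positive and negative discrepancy, as in Bollobás and Scott [3].

**Lemma 4.** There are absolute integers $r\ge2$ and $k_0$ with the following property. Let $k\ge k_0$, let $(K_{ij})_{i<j\le k}$ be independent $N(-2/\sqrt k,1)$ variables, and put $Q=\max_{S\subset[k]}K(S)\ge0$. Then
$$\mathbb E\, e^{-2(r-1)Q/\sqrt k}\le(2r^2)^{-k}.$$

*Proof.* Fix a small $\delta>0$. Let $I\subset[k]$ contain each point independently with probability $\delta$, and define
$$F(K)=\mathbb E_I\sum_{j\notin I}\Big(\sum_{i\in I}K_{ij}\Big)_+,\qquad Q^-=\max_{S\subset [k]}\big(-K(S)\big).$$
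Let $J$ be the set of $j\notin I$ with $\sum_{i\in I}K_{ij}>0$. Let $J'$ contain each point of $J$ independently with probability $\delta$. Averaging $K(I\cup J')$ over $I$ and $J'$ gives
$$Q\ \ge\ \delta^2K([k])+\delta F+\delta^2\,\mathbb E_IK(J)\ \ge\ \delta F-2\delta^2Q^-.\tag{4}$$

With $N\sim\mathrm{Bin}(k-1,\delta)$, we have
$$\mathbb EF\ge k(1-\delta)\Big(\frac{\mathbb E\sqrt N}{\sqrt{2\pi}}-2\delta\sqrt k\Big)\ge\frac{\sqrt\delta}{3}k^{3/2},$$
provided that $\delta$ is small and $k\ge k_0(\delta)$. The function $F$ is $2\delta$-Lipschitz in each coordinate, so it is $\sqrt2\,\delta k$-Lipschitz in the Euclidean norm. Hence
$$\mathbb P\big(F\le\tfrac16\sqrt\delta\,k^{3/2}\big)\le e^{-k/(144\delta)}.$$

Each $-K(S)$ is Gaussian with mean at most $k^{3/2}$ and variance at most $k^2/2$. So for $\delta\le72^{-2}$,
$$\mathbb P\Big(Q^->\frac{k^{3/2}}{36\sqrt\delta}\Big)\le2^ke^{-k/(72^2\delta)} .$$

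For small $\delta$, it follows from (4) that $Q\ge\delta^{3/2}k^{3/2}/9$ outside an event of probability $2e^{-ck/\delta}$. Taking $\delta=r^{-1/2}$, we get
$$\mathbb E\, e^{-2(r-1)Q/\sqrt k}\le2e^{-c\sqrt r\,k}+e^{-\frac29(r-1)r^{-3/4}k}.$$
This is at most $(2r^2)^{-k}$ when $r$ is a large enough constant. ∎

*Proof of Proposition 3.* Let $k_0\le k\le n$, put $\theta=k^{-1/2}$, and fix $T\subset[n]$ with $|T|=k$. Let $Q_T=\max_{S\subset T}K(S)$. On $\mathcal C$, (1) gives $2K(S)\le h(S)\le h(T)$ for all $S\subset T$. Hence, on $\mathcal C$,
$$e^{-r\theta h(T)}\le e^{-\theta h(T)}\,e^{-2(r-1)\theta Q_T}.$$

The probability measure proportional to $e^{-\theta h(T)}\gamma$ is a product measure. Under it, the coordinates inside $T$ have law $N(-2\theta,1)$. The function $\mathbf 1_{\mathcal C}$ is increasing, and $e^{-2(r-1)\theta Q_T}$ is decreasing. Harris's inequality and Lemma 4 therefore give
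$$\mathbb E\,e^{-r\theta h(T)}\le(2r^2)^{-k}\,\mathbb E\,e^{-\theta h(T)}.\tag{5}$$

If $z_1,\dots,z_n\in[0,1]$ have sum $W$, then choosing distinct indices one at a time shows that
$$(W-k)_+^k\le k!\sum_{|T|=k}\prod_{i\in T}z_i\le W^k.\tag{6}$$
Take $k=r^2\ell$ with $\ell\ge k_0$. Summing (5) over $T$ and applying (6) to both sides yields
$$\|(W_\ell-k)_+\|_k\le\frac{\|W_k\|_k}{2r^2}.$$
This also holds for $k>n$, since the left side is then zero.

Thus $a_\ell=\|W_\ell\|_\ell/\ell$ satisfies
$$a_\ell\le\frac{\|W_\ell\|_k}{\ell}\le r^2+\frac12a_{r^2\ell}.$$
Since $a_k\le n/k$, iteration gives $a_\ell\le2r^2$ for all $\ell\ge k_0$. For smaller $\ell$, use $\|W_\ell\|_\ell\le\|W_{k_0}\|_{k_0}$. ∎

We have $X(u)\le eW_k$ for $k=\lceil u^2\rceil$. So Proposition 3 and Markov's inequality give
$$\mathbb EX(u)\le Cu^2,\qquad \mathbb P\big(X(u)>Cu^2\big)\le e^{-u^2}\qquad(u\ge1).\tag{7}$$

## 4. Ties between cuts

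For $\tau\in[0,\infty)^{\mathcal S}$, define the polyhedron
$$\mathcal C_\tau=\{K:D_S\ge\tau_S\text{ for all }S\in\mathcal S\}\subset\mathcal C .$$
On its face $\mathcal C_\tau\cap\{D_S=\tau_S\}$, put the measure
$$d\lambda_S^\tau=\frac{\rho(K)}{|\nabla D_S|}\,d(\text{surface area}).$$
We write $|\lambda_S^\tau|$ for its total mass. No two of the functionals $D_S$, $S\in\mathcal S$, are proportional, so distinct faces overlap in area zero. For $\tau=0$, the measure $\lambda_S^0$ describes couplings for which flipping $S$ costs nothing.

We call $\tau$ *admissible* if $\tau_S\le|S|$ for all $S$. All sums over $S$ below run over $\mathcal S$.

### 4.1 Cheap excitations consist of small fields

**Lemma 5.** There is an absolute constant $C_1\ge1$ such that, for every $k$, every admissible $\tau$ and every $A>0$,
$$\sum_{|S|=k}\int e^{h(S)/\sqrt k}\,d\lambda_S^\tau\le e^{C_1k},\tag{8}$$
$$\mathbb E\sum_{|S|=k}e^{h(S)/\sqrt k}\,\mathbf 1\{D_S\le A\}\le e^{C_1k+10A}.\tag{9}$$

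*Proof.* Let $\tau$ be arbitrary for now. Fix $S\in\mathcal S$ with $|S|=k$, and put
$$\theta=k^{-1/2},\qquad \alpha=k/n\le\tfrac12,\qquad a_i=\mathbf 1\{i\in S\}-\alpha,\qquad B_{ij}=-a_ia_j .$$
Since $a([n])=0$, we have $D_R(B)=a(R)^2\ge0$ for every $R\subset[n]$. This is the negative-type inequality for cuts [10], and it says that $B\in\mathcal C$. Moreover,
$$D_S(B)\ge k^2/4,\qquad \sum_{i\in S}h_i(B)\le k,\qquad |B|^2\le k^2/2 .$$

Let $K$ lie on the face of $\mathcal C_\tau$ indexed by $S$. Then $K(S)=(h(S)-\tau_S)/2$ by (1), and $K([n])\ge h(S)/2$ because all $h_i\ge0$. Therefore
$$-\langle K,B\rangle=K(S)-\alpha h(S)+\alpha^2K([n])\ge\frac{(1-\alpha)^2}{2}h(S)-\frac{\tau_S}2\ge\frac{h(S)}8-\frac{\tau_S}2 .$$
For $t\in[16\theta,17\theta]$, the point $K+tB$ lies in $\mathcal C$. At that point, the function $\rho\,e^{-\theta h(S)}$ is at least
$$\rho(K)\exp\Big(\frac{t\,h(S)}8-\frac{t\tau_S}2-\frac{t^2k^2}4-\theta h(S)-\theta tk\Big)\ge\rho(K)\,e^{\theta h(S)-9\tau_S-73k-17},$$
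where $h(S)$ is evaluated at $K$.

The map $(K,t)\mapsto K+tB$ is injective, with Jacobian $D_S(B)/|\nabla D_S|$. We integrate over the face and over $t$, and use $\theta D_S(B)\ge1/4$. This gives
$$\int e^{\theta h(S)}\,d\lambda_S^\tau\le e^{100k+9\tau_S}\,\mathbb E\,e^{-\theta h(S)}.\tag{10}$$
By (6) and Proposition 3,
$$\sum_{|S|=k}\mathbb Ee^{-\theta h(S)}\le\frac{\mathbb EW_k^k}{k!}\le e^{Ck}.$$
This proves (8).

For (9), apply (10) with $\tau_S=t$ and all other thresholds zero. By Fubini's theorem, integrating its left side over $t\in[0,A]$ gives $\mathbb E[e^{\theta h(S)}\mathbf 1\{D_S\le A\}]$. Now sum over $S$. ∎

### 4.2 A balance identity

For $\varphi\in\mathbb R^n$ with $\Phi=\sum_i\varphi_i$, define the array
$$(V\varphi)_{ij}=\frac{\varphi_i+\varphi_j}{n-2}-\frac{\Phi}{(n-1)(n-2)} .$$
With $s=|S|$, direct calculation gives
$$D_S(V\varphi)=\frac{(n-s)(n-s-1)\,\varphi(S)+s(s-1)\,\varphi(S^c)}{(n-1)(n-2)} .$$
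In particular $h_i(V\varphi)=\varphi_i$, so adding $V\varphi$ to $K$ shifts the fields by exactly $\varphi$. For $\varphi\ge0$ and $S\in\mathcal S$, the formula gives
$$\tfrac14\varphi(S)\le D_S(V\varphi)\le\min\big\{\Phi,\ \varphi(S)+|S|\Phi/n\big\}.\tag{11}$$
For every $\varphi$, we also have
$$\langle K,V\varphi\rangle=\frac1{n-2}\sum_i\varphi_i(h_i-b),\qquad |V\varphi|^2\le\frac{|\varphi|^2}{n-2}.\tag{12}$$

Now let $\varphi=\varphi(h)$ be a bounded Lipschitz function of $h\in[0,\infty)^n$. Since $h\circ V$ is the identity, the vector field $K\mapsto V\varphi(h(K))$ has divergence $\sum_i\partial_i\varphi_i$. The divergence theorem for $\rho\,V\varphi$ on $\mathcal C_\tau$ gives
$$\sum_S\int D_S(V\varphi)\,d\lambda_S^\tau=\mathbb E\Big[\mathbf 1_{\mathcal C_\tau}\sum_i\Big(\frac{\varphi_i(h_i-b)}{n-2}-\partial_i\varphi_i\Big)\Big].\tag{13}$$
There is no term at infinity, because $\rho$ has Gaussian decay.

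We apply (13) to two choices of $\varphi$. By a *cutoff* we mean a Lipschitz function $\chi(h)\in[0,1]$ that is nondecreasing in each $h_i$. Put $\kappa=(4C_1)^{-2}$.

**Lemma 6 (upper bound on ties).** Let $\tau$ be admissible, let $\chi$ be a cutoff, and let $1\le u\le\sqrt{n/\kappa}$. Then
$$\sum_{|S|\le\kappa u^2}|S|\int\chi\,d\lambda_S^\tau\le\frac Cu\Big(1+\mathbb E[\chi X(u)]\Big).\tag{14}$$
Consequently, for all real $k\ge1$,
$$\sum_{|S|\le k}|S|\,|\lambda_S^\tau|\le C\sqrt k,\qquad \sum_{|S|\ge k}|\lambda_S^\tau|\le\frac C{\sqrt k}.\tag{15}$$

*Proof.* Take $\varphi_i=\chi\,(1-h_i/u)_+$. Since $b\ge0$ and $\partial_i\chi\ge0$, the right side of (13) is at most
$$\Big(\frac u{n-2}+\frac1u\Big)\mathbb E[\chi X(u)]\le\frac Cu\,\mathbb E[\chi X(u)] .$$
By (11), every integrand on the left side of (13) is nonnegative, and $D_S(V\varphi)\ge\chi|S|/8$ wherever $h(S)\le|S|u/2$. This bounds the contribution of that region to (14).

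By (8), the region where $h(S)>|S|u/2$ contributes at most
$$\sum_{1\le\ell\le\kappa u^2}\ell\,e^{C_1\ell-u\sqrt\ell/2}\le\sum_{\ell\ge1}\ell\,e^{-u\sqrt\ell/4}\le\frac Cu .$$
This proves (14).

For the first bound in (15) we may assume $k\le n$. Take $\chi=1$ and $u=\sqrt{k/\kappa}$, and use (7). The second bound follows from the first by summing over the ranges $2^jk\le|S|<2^{j+1}k$. ∎

**Lemma 7 (lower bound on ties).** Let $\chi$ be a cutoff with $\sum_i\partial_i\chi\le\eta$ almost everywhere. Let $\theta>0$ and $1\le w\le n$, and put $\Psi=\sum_ie^{-\theta h_i}$. Then
$$\frac\theta4\,\mathbb P(\chi=1,\ \Psi\ge w)\le2\sum_S\min\Big\{1,\frac{|S|}w\Big\}\int\chi\,d\lambda_S^0+\frac\eta w+\frac3{\sqrt n}.$$

*Proof.* Apply (13) with $\tau=0$ and $\varphi_i=\chi\,e^{-\theta h_i}/(\Psi+w)$. Then $\Phi\le\chi$ and $\varphi(S)\le\chi|S|/w$. So (11) gives
$$D_S(V\varphi)\le2\chi\min\{1,|S|/w\}.$$
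Since $\sum_ie^{-2\theta h_i}\le\Psi$ and $w\ge1$,
$$-\sum_i\partial_i\varphi_i\ \ge\ \chi\theta\Big(\frac\Psi{\Psi+w}-\frac{\Psi}{(\Psi+w)^2}\Big)-\frac\eta w\ \ge\ \chi\theta\,\frac{\Psi^2}{(\Psi+w)^2}-\frac\eta w .$$
The remaining term of (13) is at least $-\mathbb Eb/(n-2)$, which is at least $-3/\sqrt n$ by (3). ∎

## 5. The stability bound is saturated

**Proposition 8.** There is an absolute constant $A\ge2$ such that $m_k\le A\sqrt k$ for all $1\le k\le n/2$.

*Proof.* We claim that there are absolute constants $\beta$ and $j_0$ such that
$$\frac{m_j}j\ge e^{-\beta}\,\frac{m_k}k\qquad\text{whenever }\ k\le j\le n/2\ \text{ and }\ j_0\le j\le m_k^2 .\tag{16}$$
We will choose $\beta$ below, and we take $j_0\ge\max\{e^\beta,256/\kappa\}$.

Put $u=m_k/16$ and $v=m_j/16$. Then $\kappa u^2\ge1$ and $j\le256u^2$. By (3), also $1\le u\le v\le\sqrt n/2$. Define
$$\chi=\zeta(y_k/u)\,\zeta(y_j/v),\qquad\text{where }\zeta(t)=\min\{1,(t-1)_+\}.$$
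This is a cutoff, and $\sum_i\partial_i\chi\le 1/u+1/v\le2/u$ almost everywhere. Wherever $\chi>0$, we have $X(u)<k$ and $X(v)<j$. Hence (14) gives
$$\sum_{|S|\le\kappa u^2}|S|\int\chi\,d\lambda^0_S\le\frac{Ck}u,\qquad\sum_{|S|\le\kappa v^2}|S|\int\chi\,d\lambda^0_S\le\frac{Cj}v .$$

Split the sets $S$ by size at $\kappa u^2$ and $\kappa v^2$. We use these two bounds in the lower two ranges, and (15) in the top range. For any $w\ge1$, this gives
$$\sum_S\min\Big\{1,\frac{|S|}w\Big\}\int\chi\,d\lambda_S^0\le\frac{Ck}{wu}+\frac{Cj}{\kappa u^2v}+\frac Cv\le C\Big(\frac k{wu}+\frac1v\Big).$$

Now apply Lemma 7 with $\theta=\beta/m_j$ and $w=je^{-\beta}$. We have $\chi=1$ and $\Psi\ge w$ on the event
$$\{y_k\ge m_k/8\}\cap\{m_j/8\le y_j\le m_j\}.$$
By (2), this event has probability at least $\frac12-\frac18-\frac18=\frac14$. Since $n^{-1/2}\le8/m_j$, we obtain
$$\frac\beta{m_j}\le C_2\Big(\frac{e^\beta k}{j\,m_k}+\frac1{m_j}\Big),$$
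where the absolute constant $C_2$ does not depend on $\beta$. Choosing $\beta=2C_2$ proves (16).

Fix an integer $q\ge\max\{j_0,4e^{2\beta}\}$. Let $R=\max_{k\le n/2}m_k/\sqrt k$, and let $k$ attain this maximum.

If $qk>n/2$, then $R\le8\sqrt{2q}$ by (3).

If $qk\le n/2$ and $R^2\ge q$, then (16) applies with $j=qk$. It gives
$$\frac{m_j}{\sqrt j}\ge e^{-\beta}\sqrt q\,R\ge2R,$$
which contradicts the definition of $R$. So $R\le8\sqrt{2q}$ in all cases. ∎

For $A\le u\le\sqrt n$, Proposition 8 with $k=\lfloor u^2/A^2\rfloor$ gives
$$\mathbb P\big(X(u)\ge cu^2\big)\ge\tfrac12 .\tag{17}$$

## 6. Proof of Theorem 2

Since $\Delta_k=2G_k/\sqrt n$, it suffices to show that
$$1-e^{-ct/\sqrt k}\le\mathbb P(G_k\le t)\le Ct/\sqrt k\qquad(t>0).\tag{18}$$

Let $\tau(t)_S=t\,\mathbf 1\{|S|\ge k\}$. Almost surely, exactly one set $S$ attains the minimum defining $G_k$. Splitting according to that set and slicing by the value of $D_S$, we see that $G_k$ has density
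$$\Lambda(t)=\sum_{|S|\ge k}|\lambda_S^{\tau(t)}| .$$

**Upper bound.** For $t\le k$, the vector $\tau(t)$ is admissible, so (15) gives $\Lambda(t)\le C/\sqrt k$. This proves the upper bound in (18) for $t\le k$. For $t>k$ it is trivial.

**Lower bound.** Let $3\le j\le n/2$. Apply Lemma 7 with $\chi=1$, $\theta=1/m_j$ and $w=j/e$. Since $\Psi\ge w$ whenever $y_j\le m_j$, Proposition 8 and (15) give
$$\frac1{8A\sqrt j}\le\frac1{8m_j}\le2\Lambda(0)+\frac{C\sqrt k}j+\frac3{\sqrt n}.$$
Take $j$ to be a large constant multiple of $k$, so that the term $C\sqrt k/j$ is at most a quarter of the leftmost side. If $k\le cn$ with $c$ small enough, then $j\le n/2$, and $3/\sqrt n$ is also at most a quarter of the leftmost side. Hence
$$\Lambda(0)\ge c/\sqrt k .$$

Next we check that $\liminf_{t\downarrow0}\Lambda(t)\ge\Lambda(0)$. Let $|S|\ge k$. At almost every point of the face of $\mathcal C$ indexed by $S$, all the other defining inequalities are strict. For all small $t$, adding $t/(|S|(n-|S|))$ to every coordinate therefore moves that point to the corresponding face of $\mathcal C_{\tau(t)}$. Fatou's lemma gives the claim.

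By Prékopa's theorem, $t\mapsto\log\mathbb P(G_k>t)$ is concave. It vanishes at $t=0$, and we have just shown that its right derivative there is at most $-\Lambda(0)$. Therefore
$$\mathbb P(G_k>t)\le e^{-\Lambda(0)t}\le e^{-ct/\sqrt k}.$$
This proves (18). ∎

## 7. Proof of Theorem 1

We need one more estimate, for the smallest scale. Let $A$ be the constant of Proposition 8.

**Lemma 9.** For $0<\varepsilon\le1$, we have $\mathbb P(y_1\le\varepsilon A)\ge c\varepsilon$.

*Proof.* We first choose absolute constants $M\ge A$ and $N$ such that the event $\mathcal G$ defined by the following three conditions has probability at least $1/4$.

1. $y_1\le A$.
2. Every $S\in\mathcal S$ with $D_S\le A$ satisfies $h(S)\le M$.
3. $X(M+4A)\le N$ and $b\le n$.

Condition 1 holds with probability at least $1/2$. By (18) and (9), for any fixed $k_1$, condition 2 fails with probability at most
$$\frac{CA}{\sqrt{k_1}}+\sum_{k<k_1}e^{C_1k+10A-M/\sqrt k}.$$
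This is less than $1/8$ if we choose first $k_1$ and then $M$ large. By (7), (3) and Markov's inequality, condition 3 fails with probability less than $1/8$ when $N$ is large.

For $K\in\mathcal G$, let $v$ be the index of the smallest field, and let $T=\{i\ne v:h_i\le M\}$. Define
$$K'=K+V\big(4A\,\mathbf 1_T-(1-\varepsilon)h_v\mathbf 1_{\{v\}}\big).$$
This multiplies $h_v$ by $\varepsilon$, raises the fields in $T$ by $4A$, and leaves the other fields unchanged.

We claim that $K'\in\mathcal C$. The inequality for $S=\{v\}$ is clear. For every other $S\in\mathcal S$, (11) gives
$$D_S(K')\ge D_S(K)+A|S\cap T|-A .$$
This is nonnegative if $D_S(K)>A$. Otherwise condition 2 gives $S\subset T\cup\{v\}$, so $S$ meets $T$, and the right side is again nonnegative.

For fixed $(v,T)$, the map $K\mapsto K'$ is affine with determinant $\varepsilon$. By (12) and condition 3, $\rho(K')\ge c\rho(K)$. At most $N$ indices have field at most $M+4A$ in $K'$, and these indices include $T\cup\{v\}$. So each $K'$ arises from at most $N2^N$ pairs $(v,T)$. Changing variables gives
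$$N2^N\,\mathbb P(y_1\le\varepsilon A)\ge c\,\varepsilon\,\mathbb P(\mathcal G),$$
which proves the lemma. ∎

Lemma 9 and (17) together give
$$\mathbb EX(u)\ge c\,(u+u^2)\qquad(0<u\le\sqrt n).\tag{19}$$

**Proof of (a).** Let $f$ be the density of $h_1$. Since $p_n(x)=\sqrt n\,f(x\sqrt n)$, we must show that $f(u)$ is of order $(1+u)/n$ for $0\le u\le\sqrt n$.

Let $E$ be the array that equals 1 on the pairs containing the index 1, and 0 elsewhere. Write $K=K^\perp+h_1E/(n-1)$. Under $\gamma$, the variable $h_1$ is $N(0,n-1)$ and is independent of $K^\perp$. Thus $f(u)$ is proportional to
$$e^{-u^2/(2(n-1))}\ \gamma\Big(K^\perp+\frac{uE}{n-1}\in\mathcal C\Big).$$
The second factor is nondecreasing and right-continuous in $u$, because $\mathcal C$ is increasing and closed. Hence
$$f(u)\le Cf(u')\qquad(0\le u\le u'\le3\sqrt n).$$

Note that $\mathbb P(h_1\le u)=\mathbb EX(u)/n$. For $0\le u\le\sqrt n$, (7) gives
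$$(1+u)f(u)\le C\int_u^{2u+1}f\le\frac Cn\,\mathbb EX(2u+1)\le\frac{C(1+u)^2}n .$$
For $0<u\le\sqrt n$, (19) gives
$$uf(u)\ge c\int_0^uf=\frac cn\,\mathbb EX(u)\ge\frac{c\,(u+u^2)}n .$$
The lower bound at $u=0$ follows by right-continuity.

**Proof of (b).** By (2), $\mathbb Ey_k$ is within a constant factor of $m_k$. Proposition 8 gives $m_k\le A\sqrt k$. By (a) and (7), $\mathbb EX(u)\le C(u+u^2)$ for all $u>0$. So
$$k/2\le\mathbb EX(m_k)\le C(m_k+m_k^2),$$
which gives $m_k\ge c\sqrt k$.

**Proof of (c).** Put $u=x\sqrt n$, so that $2A\le u\le\sqrt n$. By (7), the upper bound fails with probability at most $e^{-nx^2}$.

For the lower bound, consider
$$Z=\Big(\sum_i(u-h_i)_+^2\Big)^{1/2},\qquad\text{which satisfies}\qquad \frac{u^2}4X(u/2)\le Z^2\le u^2X(u).$$
Since $|h(K)|^2\le2n|K|^2$, the function $Z$ is $\sqrt{2n}$-Lipschitz in $K$. By (17), it has a median that is at least $cu^2$. Gaussian concentration on the convex set $\mathcal C$ gives $Z\ge cu^2/2$ outside an event of probability $e^{-c'u^4/n}=e^{-c'nx^4}$. Whenever $Z\ge cu^2/2$, we have $X(u)\ge c^2u^2/4$. ∎

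## References

1. A. Auffinger, W.-K. Chen, Q. Zeng, The SK model is infinite step replica symmetry breaking at zero temperature, *Comm. Pure Appl. Math.* 73 (2020).
2. S. Boettcher, H. G. Katzgraber, D. Sherrington, Local field distributions in spin glasses, *J. Phys. A* 41 (2008); arXiv:0711.3934.
3. B. Bollobás, A. Scott, Discrepancy in graphs and hypergraphs, in *More Sets, Graphs and Numbers*, Springer, 2006.
4. G. Brightwell, K. Panagiotou, A. Steger, Extremal subgraphs of random graphs, *Random Structures Algorithms* 41 (2012).
5. L. Caffarelli, Monotonicity properties of optimal transportation and the FKG and related inequalities, *Comm. Math. Phys.* 214 (2000).
6. S. Chatterjee, Disorder chaos and multiple valleys in spin glasses, arXiv:0907.3381.
7. H.-B. Chen, FRSB in the SK spin glass: convergence to full-interval support at zero temperature, arXiv:2607.18032.
8. W.-K. Chen, M. Handschy, G. Lerman, On the energy landscape of the mixed even $p$-spin model, *Probab. Theory Related Fields* 171 (2018).
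9. B. DeMarco, J. Kahn, Turán's theorem for random graphs, arXiv preprint, 2015.
10. M. Deza, M. Laurent, *Geometry of Cuts and Metrics*, Springer, 1997.
11. J. Ding, R. Eldan, A. Zhai, On multiple peaks and moderate deviations for the supremum of a Gaussian field, *Ann. Probab.* 43 (2015).
12. D. Herman, S. Chakrabarti, J. L. Kim, G. Ozgul, A fully polynomial approximation algorithm for the Sherrington–Kirkpatrick model, arXiv:2611.05446.
13. P. Le Doussal, M. Müller, K. J. Wiese, Equilibrium avalanches in spin glasses, *Phys. Rev. B* 85 (2012); arXiv:1110.2011.
14. P. Lopatto, Full replica symmetry breaking in the Sherrington–Kirkpatrick model, arXiv:2607.11756.
15. M. Müller, M. Wyart, Marginal stability in structural, spin and electron glasses, *Annu. Rev. Condens. Matter Phys.* 6 (2015); arXiv:1406.7669.
16. OpenAI, Full support of the zero-temperature Sherrington–Kirkpatrick order parameter, preprint, 2026, github.com/openai/math.
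17. R. G. Palmer, C. M. Pond, Internal field distributions in model spin glasses, *J. Phys. F* 9 (1979), 1451.
18. S. Pankov, Low-temperature solution of the Sherrington–Kirkpatrick model, *Phys. Rev. Lett.* 96 (2006), 197204.
19. A. Prékopa, On logarithmic concave measures and functions, *Acta Sci. Math. (Szeged)* 34 (1973).
20. H.-J. Sommers, W. Dupont, Distribution of frozen fields in the mean-field theory of spin glasses, *J. Phys. C* 17 (1984).
21. D. J. Thouless, P. W. Anderson, R. G. Palmer, Solution of 'Solvable model of a spin glass', *Philos. Mag.* 35 (1977), 593.
22. L. Yan, M. Baity-Jesi, M. Müller, M. Wyart, Dynamics and correlations among soft excitations in marginally stable glasses, arXiv:1501.03017.
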